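\documentclass{amsart}

\usepackage{amssymb}
\usepackage{booktabs}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{step}[thm]{Step}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\coh}{\widetilde{\pi}^{0}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Exotic complex projective spaces]
{Exotic Complex Projective Spaces in All Large Dimensions via Synthetic Methods}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that $\CP^n$ has an exotic smooth structure for all but finitely many $n$, and that the number of such structures is at least $\exp((\frac12-o(1))n^{1/3})$. The structures are detected by synthetic cell complexes at primes of size about $n^{1/3}$.
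\end{abstract}

\maketitle

\section{Introduction}
\label{sctn:intro}

This paper concerns the number
\[
\sigma(n)=\#\{\text{smooth manifolds homeomorphic to }\CP^n\}/\text{diffeomorphism}.
\]
For $n\geq 3$ this number is finite, and $\CP^n$ has an exotic smooth structure exactly when $\sigma(n)\geq 2$. Deciding when this happens is the projective counterpart of deciding which spheres have exotic structures. At odd primes, smoothing theory relates it to the reduced stable cohomotopy group $\coh(\CP^n)$. An exotic $2n$-sphere does not answer the question by itself, because connected sum with it need not change the diffeomorphism type of $\CP^n$.

The cohomotopy approach goes back to Brumfiel \cite{Brumfiel}. It is known that $\sigma(3)=1$ and $\sigma(4)=2$ \cite{Kasilingam}, and connected sums with exotic spheres are studied in \cite{FJ}, \cite{BK} and \cite{BB}. The strongest general result known to us is due to Hou, Kong and Xu \cite[Theorem 9.1]{HKX}, who prove that $\sigma(n)\geq 2$ for a set of integers $n$ of density one. That statement allows infinitely many exceptions. We show that there are only finitely many.

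\begin{thm}
\label{thm:main}
\mbox{}
\begin{enumerate}
\item
The manifold $\CP^n$ has an exotic smooth structure for every $n\geq 10^{27}$.
\item
As $n\to\infty$, we have $\log\sigma(n)\geq(\frac12-o(1))\,n^{1/3}$.
\end{enumerate}
\end{thm}

The bound $10^{27}$ has not been optimized. We do not determine the finite set of exceptions.

Hou, Kong and Xu use the periodic families $\beta_{sp/j}$, and each prime $p\geq5$ gives them a proportion of roughly $1/p$ of all dimensions. We use instead the finitely many products $\beta_1^r\beta_s$ in the first $2p^3$ stems, and we let $p$ grow with $n$. When $p$ is slightly larger than $n^{1/3}$, these products account for nearly all of the dimensions close to $n$. The homotopical input is the following theorem, in which
\[
k(r,s)=(r+s)(p^2-1)-(r+1)p
\]
is half of the stem of $\beta_1^r\beta_s$.

\begin{thm}
\label{thm:window}
Let $p\geq5$ be prime, and let $r,s\geq1$ satisfy $r+s\leq p-1$. If
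\[
k(r,s)\leq n\leq k(r,s)+p-2,
\]
then $\coh(\CP^n)$ has an element of order $p$.
\end{thm}

Table \ref{tab:five} shows the dimensions obtained at the prime $5$. In general, put $t=r+s$. For fixed $t$, the intervals in Theorem \ref{thm:window} fill the range from $t(p^2-p-1)$ to $t(p^2-1)-p-2$, apart from one integer in every $p$. This is a proportion of about $t/p$ of the distance from one value of $t$ to the next. To deduce Theorem \ref{thm:main}, we show that no large $n$ is missed by every prime.

\begin{table}[ht]
\caption{The dimensions given by Theorem \ref{thm:window} for $p=5$}
\label{tab:five}
\begin{tabular}{llll}
\toprule
$(r,s)$ & element & stem & $n$ \\
\midrule
$(1,1)$ & $\beta_1^2$ & $76$ & $38$--$41$ \\
$(2,1)$ & $\beta_1^3$ & $114$ & $57$--$60$ \\
$(1,2)$ & $\beta_1\beta_2$ & $124$ & $62$--$65$ \\
$(3,1)$ & $\beta_1^4$ & $152$ & $76$--$79$ \\
$(2,2)$ & $\beta_1^2\beta_2$ & $162$ & $81$--$84$ \\
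$(1,3)$ & $\beta_1\beta_3$ & $172$ & $86$--$89$ \\
\bottomrule
\end{tabular}
\end{table}

Our proof of Theorem \ref{thm:window} is phrased in terms of a device of Burklund, Isaksen and Xu \cite[Section 2]{BIX}. They build a synthetic cell complex whose attaching maps are multiples of the deformation parameter $\lambda$. Such a complex splits modulo $\lambda$, and there a composite through it can be identified by algebra. They use this to show that an element of the Adams spectral sequence survives. We need to show that a composite is non-zero after inverting $\lambda$. For that purpose we keep a few attaching maps, and we make all of the others divisible by $\lambda$.

\begin{rmk}
Two further ingredients are not new. Both the passage from cohomotopy to smooth structures and the extension of a class across $p-1$ consecutive dimensions are used in \cite{HKX}. We include the arguments because we need a count of the resulting manifolds.
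\end{rmk}

\subsection{The synthetic Adams--Novikov spectral sequence}
\label{subsctn:synthetic}

We work with $p$-local $BP$-synthetic spectra. We need the following facts from \cite{Pstragowski} and \cite[Section 9]{BHS}, where the parameter $\lambda$ is called $\tau$.

Synthetic spectra form a stable symmetric monoidal $\infty$-category. It has spheres $S^{d,f}$, indexed by stem $d$ and filtration $f$, and its categorical suspension is $\Sigma^{1,-1}$. There is an element $\lambda$ of $\pi_{0,-1}S^{0,0}$. There is also a functor $\nu$ from spectra to synthetic spectra, with $\nu S^d=S^{d,0}$ and $\nu\Sigma X\simeq\Sigma^{1,0}\nu X$.
\begin{enumerate}
\item[(S1)]
Inverting $\lambda$ is an exact functor to spectra, and $\lambda^{-1}\nu X\simeq X$. If $B$ is a finite spectrum with free $BP$-homology, then $\nu B$ is compact. Hence, for every synthetic spectrum $W$,
\[
[B,\lambda^{-1}W]=\colim_a\,[\Sigma^{0,-a}\nu B,W].
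\]
\item[(S2)]
The cofiber $S^{0,0}/\lambda$ is a commutative algebra. The group $\pi_{d,f}(\nu X/\lambda)$ is naturally isomorphic to
\[
E_2^{d,f}(X)=\Ext^{f,d+f}_{BP_*BP}(BP_*,BP_*X),
\]
and this isomorphism is multiplicative when $X$ is the sphere.
\item[(S3)]
Every permanent cycle in $E_2^{d,f}(S^0)$ is the reduction modulo $\lambda$ of an element of $\pi_{d,f}S^{0,0}$.
\end{enumerate}

\subsection{Organization}

Section \ref{sctn:class} proves Theorem \ref{thm:window}. It uses three lemmas about the Adams--Novikov $E_2$-page, which are placed at the start of Section \ref{sctn:computations} and do not depend on Section \ref{sctn:class}. The rest of Section \ref{sctn:computations} converts cohomotopy classes into manifolds, counts the primes that apply to a given $n$, and proves Theorem \ref{thm:main}.

\subsection{Notation}

The letter $p$ denotes a prime that is at least $5$, and $q=2p-2$. In Sections \ref{sctn:class} and \ref{subsctn:E2}, all spectra are $p$-local, the integers $r$ and $s$ are as in Theorem \ref{thm:window}, and $k=k(r,s)$. In those sections we also write
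\[
\mathcal M=\{m: 1\leq m\leq k,\ m\equiv k \pmod{p-1}\}
\]
and
\[
m_i=k(r-1,i)+p-2\qquad\text{for } i\geq1.
\]
The elements $\alpha_1$ and $\beta_i$ of the $E_2$-page lie in stems $q-1$ and $(ip+i-1)q-2$, and in filtrations $1$ and $2$. Each $\beta_i$ is a permanent cycle \cite{Smith}. Logarithms are natural.

\section{The cohomotopy class detected by $\beta_1^r\beta_s$}
\label{sctn:class}

Here is the plan. Collapsing onto the top cell and then applying $\beta_1^r\beta_s$ gives a stable map $\CP^k\to S^{2k}\to S^0$. This map extends over the next $p-2$ cells because those cells belong to other $p$-local summands of projective space. The difficulty is that the map might be null. A null-homotopy would come from elements of odd stems on lower cells.

Suppose that we lift the dual of projective space to a synthetic complex in which every attaching map is divisible by $\lambda$. Modulo $\lambda$, this complex is a wedge of spheres, and our class is visibly non-zero. However, the class could still be annihilated by a power of $\lambda$. The possible causes are the elements in stem $1$ of the wedge of spheres. There are $s$ of these, namely $\alpha_1\beta_1^{r-1}\beta_i$ on the cell indexed by $m_i$, for $1\leq i\leq s$.

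Each of these elements is a multiple of $\alpha_1$, and it lies on a cell to which the next cell is attached by $\alpha_1$. We therefore retain these $s$ attaching maps. In the resulting complex, nothing is left in stem $1$ modulo $\lambda$.

\subsection{The construction of a complex $W$}
\label{subsctn:W}

Fix $n$ with $k\leq n\leq k+p-2$.

\begin{step}
\label{step:Y}
The $p$-local spectrum $\Sigma^\infty\CP^n$ is a wedge of $p-1$ summands, each of which carries the homology in the dimensions $2m$ for one residue class of $m$ modulo $p-1$ \cite{MNT}. Let $Y$ be the summand for the residue class of $k$. Since $n<k+p-1$, the spectrum $Y$ has one cell in dimension $2m$ for each $m$ in $\mathcal M$, and no others.

Let $x$ generate $H^2(\CP^n;\F_p)$. Then $P^1x^m=mx^{m+p-1}$, and $P^1$ detects the generator $\alpha_1$ of $\pi_{q-1}S^0$. So if $p\nmid m$ and both cells are present, then the cell of $Y$ in dimension $2m+q$ is attached to the cell in dimension $2m$ by a unit multiple of $\alpha_1$.
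\end{step}

\begin{step}
\label{step:Z}
Let $Z$ be the Spanier--Whitehead dual of $Y$. It has one cell in dimension $-2m$ for each $m$ in $\mathcal M$, and $\pi_0Z$ is a summand of the finite group $\coh(\CP^n)_{(p)}$.

By Lemma \ref{lem:pairs}, the sets $\{m_i,\,m_i-(p-1)\}$ for $1\leq i\leq s$ are disjoint subsets of $\mathcal M$ that do not contain $k$. Take the skeletal filtration of $Z$, and omit the stages that separate the two cells in such a pair. We obtain a filtration
\[
S^{-2k}=Z_0\to Z_1\to\cdots\to Z_\ell=Z.
\]
Put $B_0=Z_0$ and $B_j=Z_j/Z_{j-1}$. Each $B_j$ is of one of the following two types.
\begin{enumerate}
\item[(I)]
A sphere $S^{-2m}$, where $m$ is in $\mathcal M$ and is not one of $m_1,\dots,m_s$.
\item[(II)]
A complex $S^{-2m_i}\cup e^{-2m_i+q}$, where $1\leq i\leq s$.
\end{enumerate}
Lemma \ref{lem:pairs} also shows that $p$ does not divide $m_i-(p-1)$. By Step \ref{step:Y} and duality, the attaching map in type (II) is a unit multiple of $\alpha_1$. Figure \ref{fig:Z} shows the first example.
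\end{step}

\begin{figure}[ht]
\caption{The cells of $Z$ for $p=5$ and $r=s=1$, in increasing order of dimension. Only the retained attaching map is drawn.}
\label{fig:Z}
\[
\xymatrix@C=12pt{
*+[F]{-76} & *+[F]{-68} & \cdots & *+[F]{-44} \ar@{-}[rr]^-{\alpha_1} && *+[F]{-36} & \cdots & *+[F]{-4}
}
\]
\end{figure}

\begin{step}
\label{step:W}
We construct synthetic spectra $W_0\to W_1\to\cdots\to W_\ell$ that become $Z_0\to Z_1\to\cdots\to Z_\ell$ after inverting $\lambda$. Start with $W_0=S^{-2k,0}$.

Suppose that $W_{j-1}$ has been constructed. The spectrum $Z_j$ is the cofiber of a map $\varphi_j:\Sigma^{-1}B_j\to Z_{j-1}$. The source is finite and has free $BP$-homology. By (S1), there are an integer $a_j$ and a map
\[
\psi_j:\Sigma^{-1,-a_j}\nu B_j\to W_{j-1}
\]
that becomes $\varphi_j$ after inverting $\lambda$. The map $\lambda\psi_j$ also becomes $\varphi_j$. Define $W_j$ by the cofiber sequence
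\[
\xymatrix{
\Sigma^{-1,-a_j-1}\nu B_j \ar[r]^-{\lambda\psi_j} & W_{j-1} \ar[r] & W_j.
}
\]
Then $\lambda^{-1}W_j\simeq Z_j$, compatibly with the maps from $Z_{j-1}$.

Let $W=W_\ell$, and let $\iota:S^{-2k,0}\to W$ be the inclusion of $W_0$.
\end{step}

\subsection{The map $g:S^{0,2r+2}\to W$}

\begin{step}
\label{step:g}
By (S3), we may choose lifts $\widetilde\beta_1$ and $\widetilde\beta_s$ of $\beta_1$ and $\beta_s$ to $\pi_{*,2}S^{0,0}$. The product $\widetilde\beta_1^{\,r}\widetilde\beta_s$ lies in $\pi_{2k,2r+2}S^{0,0}$. Define $g$ to be the composite
\[
\xymatrix{
S^{0,2r+2} \ar[rr]^-{\widetilde\beta_1^{\,r}\widetilde\beta_s} && S^{-2k,0} \ar[r]^-{\iota} & W.
}
\]
\end{step}

\subsection{Reduction modulo $\lambda$}

\begin{prop}
\label{prop:split}
There is an equivalence
\[
W/\lambda\simeq S^{-2k,0}/\lambda\ \vee\ \bigvee_{j=1}^{\ell}\Sigma^{0,-a_j-2}\,\nu B_j/\lambda,
\]
under which $\iota/\lambda$ is the inclusion of the first summand.
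\end{prop}

\begin{proof}
Multiplication by $\lambda$ is null on $S^{0,0}/\lambda$, because this object is an algebra in which $\lambda$ is zero. Therefore $\lambda\psi_j$ becomes null after smashing with $S^{0,0}/\lambda$. The cofiber sequence of Step \ref{step:W} then splits, and gives
\[
W_j/\lambda\simeq W_{j-1}/\lambda\ \vee\ \Sigma^{1,-1}\Sigma^{-1,-a_j-1}\nu B_j/\lambda.
\]
The result follows by induction on $j$.
\end{proof}

\begin{lemma}
\label{lem:nonzero}
The element $g$ of $\pi_{0,2r+2}W$ is non-zero.
\end{lemma}

\begin{proof}
By (S2) and Proposition \ref{prop:split}, the first component of the reduction of $g$ is the element $\beta_1^r\beta_s$ of $E_2^{2k,2r+2}(S^0)$. This element is non-zero by Lemma \ref{lem:stems}.
\end{proof}

\begin{lemma}
\label{lem:injective}
Multiplication by $\lambda$ is injective on $\pi_{0,*}W$.
\end{lemma}

\begin{proof}
By (S2) and Proposition \ref{prop:split}, the group $\pi_{1,*}(W/\lambda)$ is the direct sum of the groups $E_2^{1,*}(B_j)$, up to shifts of filtration. These groups vanish by Lemma \ref{lem:stems} in type (I), and by Lemma \ref{lem:two-cell} in type (II). Now use the exact sequence
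\[
\pi_{1,f-2}(W/\lambda)\longrightarrow\pi_{0,f}W\xrightarrow{\ \lambda\ }\pi_{0,f-1}W.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:window}]
Lemmas \ref{lem:nonzero} and \ref{lem:injective} show that no power of $\lambda$ annihilates $g$. By (S1), the image of $g$ in $\pi_0(\lambda^{-1}W)=\pi_0Z$ is non-zero. This group is a summand of the finite $p$-group $\coh(\CP^n)_{(p)}$.
\end{proof}

\begin{rmk}
The integers $a_j$ were not determined, and they are not needed, because stem $1$ vanishes in every filtration. In the range that we use, the argument can also be phrased in terms of the Atiyah--Hirzebruch spectral sequence for $Z$. The retained attaching maps then correspond to its first differential.
\end{rmk}

\section{Computations}
\label{sctn:computations}

\subsection{The $E_2$-page}
\label{subsctn:E2}

We use the following description of the Adams--Novikov $E_2$-page of the sphere \cite[Theorem 4.4.20]{Ravenel}. The corresponding homotopy groups were computed by Toda \cite{Toda}. Consider the stems $d$ with
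\begin{equation}
\label{eq:range}
0<d<2(p^3-p^2-p).
\end{equation}
The upper bound is the stem of $\beta_1^p$. In this range, filtration $0$ is zero, and filtration $1$ is concentrated in the stems congruent to $-1$ modulo $q$. The part in filtration at least $2$ is an $\F_p$-vector space, with basis the elements
\[
\beta_1^j\beta_i,\qquad \alpha_1\beta_1^j\beta_i\qquad(j\geq0,\ i\geq1,\ i+j\leq p-1).
\]
These lie in stems $2k(j,i)$ and $2k(j,i)+2p-3$, and in filtrations $2j+2$ and $2j+3$. In particular, a non-zero element of stem $d$ and filtration $f$ in this range satisfies $f\leq2p-1$ and $d\equiv-f\pmod q$.

\begin{lemma}
\label{lem:pairs}
The sets $\{m_i,\,m_i-(p-1)\}$ for $1\leq i\leq s$ are disjoint subsets of $\mathcal M\setminus\{k\}$, and $p$ does not divide $m_i-(p-1)$ for these $i$. If $i>s$, then $m_i>k$.
\end{lemma}

\begin{proof}
The definitions give
\[
m_i=k-(p-1)^2-(s-i)(p^2-1).
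\]
Thus $m_i\equiv k\pmod{p-1}$, and consecutive values differ by $p^2-1$. Moreover, $m_s<k$ and $m_{s+1}=k+2(p-1)$. Next,
\[
m_i-(p-1)=k(r-1,i)-1=(r-1+i)(p^2-1)-rp-1.
\]
This number is positive, and it is congruent to $-(r+i)$ modulo $p$. For $1\leq i\leq s$, we have $2\leq r+i\leq p-1$.
\end{proof}

\begin{lemma}
\label{lem:stems}
The element $\beta_1^r\beta_s$ of the $E_2$-page is non-zero. For $m$ in $\mathcal M$, the group $E_2^{2m+1,*}(S^0)$ is zero unless $m=m_i$ for some $1\leq i\leq s$. In that case it is generated by $\alpha_1\beta_1^{r-1}\beta_i$.
\end{lemma}

\begin{rmk}
The hypothesis $r\geq1$ is what keeps the image of $J$ out of these stems.
\end{rmk}

\begin{proof}
Since $r\geq1$ and $r+s\leq p-1$, we have
\[
k\leq(p-1)(p^2-1)-2p=p^3-p^2-3p+1.
\]
Hence all positive stems up to $2k+1$ satisfy \eqref{eq:range}. This gives the first claim.

For $m$ in $\mathcal M$, we have $2m\equiv2k\equiv-2(r+1)\pmod q$. So a non-zero element of stem $2m+1$ has filtration $f\equiv2r+1\pmod q$. As $1\leq f\leq2p-1$ and $3\leq2r+1\leq2p-3$, it follows that $f=2r+1$. The basis elements of this filtration are the elements $\alpha_1\beta_1^{r-1}\beta_i$, and they lie in the distinct stems
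\[
2k(r-1,i)+2p-3=2m_i+1.
\]
Finally, $m_i\leq k$ implies that $i\leq s$, by Lemma \ref{lem:pairs}.
\end{proof}

\begin{lemma}
\label{lem:two-cell}
Let $1\leq i\leq s$, and let $B=S^{-2m_i}\cup e^{-2m_i+q}$, with attaching map a unit multiple of $\alpha_1$. Then $E_2^{1,*}(B)=0$.
\end{lemma}

\begin{proof}
Put $m=m_i-(p-1)$, so that the top cell has dimension $-2m$. The two cells give a short exact sequence in $BP$-homology, and hence an exact sequence
\[
E_2^{2m+2,*-1}(S^0)\xrightarrow{\ \alpha_1\ }E_2^{2m_i+1,*}(S^0)\longrightarrow E_2^{1,*}(B)\longrightarrow E_2^{2m+1,*}(S^0).
\]
By Lemma \ref{lem:pairs}, the integer $m$ lies in $\mathcal M$ and is not one of $m_1,\dots,m_s$. So the last group is zero by Lemma \ref{lem:stems}. The first group contains $\beta_1^{r-1}\beta_i$, since $2m+2=2k(r-1,i)$. Lemma \ref{lem:stems} now shows that the first map is surjective.
\end{proof}

\subsection{Counting manifolds}

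\begin{prop}
\label{prop:count}
Let $n\geq3$, and let $N$ be the odd part of the order of $\coh(\CP^n)$. Then $\sigma(n)\geq(N+1)/2$.
\end{prop}

\begin{rmk}
We use the following standard facts \cite{KS}, \cite{MM}. For a closed smooth manifold $M$ of dimension at least $5$, concordance classes of homeomorphisms $h:M'\to M$ from smooth manifolds correspond bijectively to elements of $[M,\Top/O]$. The image of such a class in $[M,G/O]$ is the normal invariant of $h$. The normal invariant of a homotopy equivalence is unchanged by homotopy and by precomposition with a diffeomorphism, and it is zero for a diffeomorphism. Finally,
\[
SO\to SG\to G/O\qquad\text{and}\qquad \Top/O\to G/O\to G/\Top
\]
are fiber sequences of infinite loop spaces, and $\pi_jG/\Top$ is $\Z$, $0$, $\Z/2$, $0$ for positive $j$ congruent to $0$, $1$, $2$, $3$ modulo $4$.
\end{rmk}

\begin{proof}
Let $M=\CP^n$. The space $SG$ is a component of $\Omega^\infty\Sigma^\infty S^0$, so the finite abelian groups $[M,SG]$ and $\coh(M)$ have the same order. Let $A$ be the subgroup of elements of odd order in $[M,SG]$. It has order $N$.

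The cells of $M$ have even dimensions, and $\pi_{2j}SO$ is $0$ or $\Z/2$. Hence $[M,SO]$ is a finite $2$-group, and $A$ injects into $[M,G/O]$. After inverting $2$, the homotopy groups of $G/\Top$ are free and concentrated in even degrees. The Atiyah--Hirzebruch spectral sequence then collapses, and shows that $[M,G/\Top]$ has no odd torsion. So $A$ maps to zero in $[M,G/\Top]$, and its image in $[M,G/O]$ comes from $[M,\Top/O]$. We conclude that there are homeomorphisms $h:M'\to M$ from smooth manifolds with $N$ different normal invariants, one of which is zero.

Homotopy classes of self-maps of $M$ are classified by their effect on $H^2(M;\Z)$. Thus every self-equivalence is homotopic to the identity or to complex conjugation $c$. If $h:M'\to M$ is a homotopy equivalence, then every homotopy equivalence $M'\to M$ is homotopic to $h$ or to $ch$. So each diffeomorphism type accounts for at most two normal invariants. The standard type accounts only for zero, because $c$ is a diffeomorphism. Therefore $\sigma(n)\geq1+(N-1)/2$.
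\end{proof}

\subsection{Counting primes}

\begin{defn}
\label{defn:admissible}
For a positive integer $n$ and a prime $p\geq5$, put
\[
t=\left\lfloor\frac{n}{p^2-1}\right\rfloor+1,\qquad D=t(p^2-1)-n.
\]
We call $p$ \emph{admissible} for $n$ if $t\leq p-1$ and
\[
\text{(a)}\ \ D>p,\qquad\text{(b)}\ \ D\leq tp,\qquad\text{(c)}\ \ p\nmid n+t+1.
\]
\end{defn}

\begin{lemma}
\label{lem:admissible}
If $p$ is admissible for $n$, then $p$ divides the order of $\coh(\CP^n)$.
\end{lemma}

\begin{proof}
Let $r=\lceil D/p\rceil-1$ and $s=t-r$. Conditions (a) and (b) give $r\geq1$ and $s\geq1$, and we have $r+s=t\leq p-1$. The difference
\[
n-k(r,s)=(r+1)p-D
\]
lies between $0$ and $p-1$. It equals $p-1$ only when $D\equiv1\pmod p$. Condition (c) excludes this, since $D\equiv-t-n\pmod p$. So Theorem \ref{thm:window} applies.
\end{proof}

\begin{prop}
\label{prop:explicit}
Every $n\geq10^{27}$ has an admissible prime.
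\end{prop}

\begin{rmk}
The proof uses the fact that $t+2p$ changes slowly when $p$ is close to $n^{1/3}$. Each value of $t+2p$ is shared by many primes, and at most four of them are inadmissible. The only analytic input is Dusart's estimate \cite[Theorem 4.2]{Dusart} for $\vartheta(x)=\sum_{p\leq x}\log p$, namely
\begin{equation}
\label{eq:dusart}
|\vartheta(x)-x|<\frac{0.2\,x}{\log^2x}\qquad\text{for } x\geq3594641.
\end{equation}
\end{rmk}

\begin{proof}
Let $P>1$ be the real number such that $(P-1)(P^2-1)=n$. Then $P^3>n$, so $P>10^9$. Put
\[
L=\log P>20.7,\qquad U=\frac{P}{24L}.
\]
We consider only the primes in the interval $(P,P+U]$. For these, $n/(p^2-1)<P-1<p-1$, so $t\leq p-1$.

For $x\geq P$, define
\[
F(x)=\frac{n}{x^2-1}+2x.
\]
Then
\[
F'(x)=2-\frac{2nx}{(x^2-1)^2},\qquad F''(x)=\frac{n(6x^2+2)}{(x^2-1)^3}.
\]
The function $F''$ is positive and decreasing. Also,
\[
F(P)=3P-1,\qquad F'(P)=\frac{2}{P+1},\qquad F''(P)\leq\frac6P.
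\]
Thus $F'$ is positive, increasing and concave, and
\begin{equation}
\label{eq:levels}
F(P+U)-F(P)\leq\frac{2U+3U^2}{P}.
\end{equation}
Define the \emph{level} of $p$ to be the integer
\[
T=t+2p=\lfloor F(p)\rfloor+1.
\]
Then $T-1\leq F(p)<T$, and $D=(p^2-1)(T-F(p))$. We bound the number of primes of a fixed level $T$ that fail each condition of Definition \ref{defn:admissible}.

Suppose that $p$ fails (a). Then
\[
T-F(p)\leq\frac{p}{p^2-1}<\frac1{P-1}.
\]
Any larger prime $p'$ is at least $p+2$, so
\[
F(p')-F(p)\geq2F'(P)=\frac4{P+1}>\frac1{P-1}.
\]
Hence $F(p')>T$. So $p$ is the largest prime of its level.

Suppose that $p$ fails (b). Since $t>n/(p^2-1)$, we have
\[
T-F(p)>\frac{tp}{p^2-1}>\frac{np}{(p^2-1)^2}=1-\frac{F'(p)}2.
\]
That is, $F(p)-(T-1)<F'(p)/2$. If $p'$ is a smaller prime in our interval, then $P<p'\leq p-2$, and the concavity of $F'$ gives
\[
F(p)-F(p')\geq\int_{p-2}^{p}F'(x)\,dx\geq F'(p-2)+F'(p)>F'(p).
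\]
Hence $F(p')<T-1$. So $p$ is the smallest prime of its level.

Suppose that $p$ fails (c). Since $T\equiv t\pmod p$, the prime $p$ divides $n+T+1$. By \eqref{eq:levels} we have $T\leq4P$, so
\[
n+T+1\leq P^3-P^2+3P+2<P^3.
\]
At most two primes greater than $P$ divide this number.

Each level therefore contains at most four inadmissible primes. By \eqref{eq:levels}, the total number of inadmissible primes in the interval is at most
\[
4\left(\frac{2U+3U^2}{P}+2\right)\leq\frac{P}{48L^2}+9<0.0209\,\frac{P}{L^2}+9.
\]
On the other hand, \eqref{eq:dusart} gives
\[
\vartheta(P+U)-\vartheta(P)\geq U-\frac{0.2\,(2P+U)}{L^2}
=\frac PL\left(\frac1{24}-\frac{0.4}{L}-\frac{0.2}{24L^2}\right)>0.0223\,\frac PL.
\]
Since $\log(P+U)<1.0001L$, the interval contains more than $0.0222\,P/L^2$ primes. Finally, $P/L^2>2\cdot10^6$, so $0.0013\,P/L^2>9$. Some prime in the interval is admissible.
\end{proof}

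\begin{prop}
\label{prop:asymptotic}
As $n\to\infty$,
\[
\sum_{p\ \mathrm{admissible\ for}\ n}\log p\ \geq\ \left(\tfrac12-o(1)\right)n^{1/3}.
\]
\end{prop}

\begin{rmk}
We use a special case of the equidistribution estimate of Matom\"aki, Radziwi{\l}{\l}, Shao, Tao and Ter\"av\"ainen \cite[Section 1]{MRSTT}. Write $e(y)=e^{2\pi iy}$. If $I$ is an interval in $[Q,2Q]$, and $y$ and $z$ are real numbers of absolute value at most $Q^4$, then
\begin{equation}
\label{eq:equi}
\sum_{p\in I}e\left(\frac yp+\frac z{p^2}\right)=\int_Ie\left(\frac yx+\frac z{x^2}\right)\frac{dx}{\log x}+O\left(\frac{Q}{\log^2Q}\right).
\end{equation}
This estimate is not needed for part (1) of Theorem \ref{thm:main}.
\end{rmk}

\begin{proof}
Put $X=n^{1/3}$. Fix real numbers $1<u<v\leq2u$, and let $I=(uX,vX]$. By the prime number theorem, $I$ contains $(v-u+o(1))X/\log X$ primes.

Let $(a,b)$ be a fixed non-zero pair of integers. For large $n$, the derivative of $an/x+bn/x^2$ is monotone on $I$, and its absolute value is at least $v^{-3}$. Integration by parts shows that the integral in \eqref{eq:equi}, with $y=an$ and $z=bn$, is $O(1)$. So the sum is $o(X/\log X)$. By Weyl's criterion, the points $(n/p,\,n/p^2)$ for primes $p$ in $I$ become equidistributed in $\mathbb R^2/\Z^2$ as $n\to\infty$.

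Uniformly for $p$ in $I$, we have
\[
\frac{n}{p^2-1}=\frac n{p^2}+O(X^{-1}),\qquad
v^{-3}<\frac tp<\frac{t+1}{p}\leq u^{-3}+O(X^{-1}).
\]
In particular, $t\leq p-1$ for large $n$. Fix a small $\delta>0$. The number $D/(p^2-1)$ is $1$ minus the fractional part of $n/(p^2-1)$. Hence, for large $n$, conditions (a) and (b) hold whenever the fractional part of $n/p^2$ lies in
\[
[\,1-v^{-3}+\delta,\ 1-\delta\,].
\]
If (c) fails, then $-n/p\equiv(t+1)/p\pmod1$. For large $n$, this confines $n/p$ to a fixed arc of length $u^{-3}-v^{-3}+\delta$ in $\mathbb R/\Z$.

Apply equidistribution, and then let $\delta$ tend to zero. Since $\log p\sim\log X$ on $I$, we obtain
\[
\liminf_{n\to\infty}\ \frac1X\sum_{\substack{p\in I\\ \text{admissible}}}\log p\ \geq\ (v-u)\,v^{-3}\left(1-u^{-3}+v^{-3}\right).
\]
Add these inequalities over a partition of $[1+\varepsilon,1/\varepsilon]$. As the mesh and then $\varepsilon$ tend to zero, the right side tends to $\int_1^\infty u^{-3}\,du=\frac12$.
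\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n\geq3$. By Lemma \ref{lem:admissible}, the product $\Pi$ of the admissible primes for $n$ divides the odd part of the order of $\coh(\CP^n)$. Proposition \ref{prop:count} gives $\sigma(n)\geq(\Pi+1)/2$. Part (1) now follows from Proposition \ref{prop:explicit}, and part (2) follows from Proposition \ref{prop:asymptotic}.
\end{proof}

\end{document}
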